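\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{thmintrod}{Theorem}
\newtheorem*{propapp}{Proposition A}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The Maximum Injectivity Radius in Large Dimension]
{The Maximum Injectivity Radius\\ of Hyperbolic Manifolds of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every finite volume hyperbolic manifold of even dimension $n$ contains an embedded ball of radius $c/\log n$, where $c>0$ is a universal constant. The same holds in odd dimensions, except possibly for manifolds of universally bounded diameter and of volume less than $\vol(\Sph^n)/(\log n)^n$.
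\end{abstract}
\maketitle

\section{Introduction}

Let $r(M)$ be the maximum injectivity radius of a complete hyperbolic $n$-manifold $M$ of finite volume, that is, the radius of its largest embedded ball. We prove the following.

\begin{thmintrod}\label{main}
There is a universal constant $c>0$ such that, for every $n\geq 2$ and every hyperbolic $n$-manifold $M$,
$$r(M)\geq c\,\min\left\{\frac{1}{\log n},\ \left(\frac{\vol(M)}{\vol(\Sph^n)}\right)^{1/n}\right\},$$
and such that $r(M)\geq c/\log n$ whenever $n$ is even.
\end{thmintrod}

The problem behind this result is to understand how the Kazhdan--Margulis theorem \cite{KM} depends on the dimension. That theorem bounds $r(M)$ from below in terms of $n$ alone. Does the best such bound go to zero as $n$ grows, and if so, how fast? (See for instance the introduction of \cite{philippe}.) Small volume would be an obvious obstruction, since $r(M)$ is at most a universal multiple of $(\vol(M)/\vol(\Sph^n))^{1/n}$. Theorem \ref{main} says that below the scale $1/\log n$ there is no other obstruction. We deduce it from a statement that involves neither volume nor parity.

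\begin{thmintrod}\label{diameter}
There are universal constants $c,D>0$ such that every hyperbolic $n$-manifold of diameter at least $D$ contains an embedded ball of radius $c/\log n$.
\end{thmintrod}

In dimension two, sharp bounds are due to Yamada \cite{yamada} for surfaces and to Fanoni \cite{fanoni} for orbifolds. For manifolds with cusps, Gendulphe \cite{gendulphe} found a bound independent of $n$. For closed manifolds, the bounds of Martin \cite{martin} and of Friedland and Hersonsky \cite{FH} decay exponentially in $n$, as does Kellerhals' estimate of the Margulis constant \cite{kellerhals}. Kapovich showed that the Margulis constant of $\HH^n$ is at most $C/\sqrt n$ (see \cite[Section 5]{belolipetsky}), so no estimate of that constant can produce balls as large as those found here.

Two things are not proved. We do not remove the factor $\log n$, so we do not decide whether there is a bound independent of the dimension. In odd dimensions, we do not exclude manifolds of volume less than $\vol(\Sph^n)/(\log n)^n$. For large $n$ such a manifold could not be arithmetic, and it would contradict the minimal volume conjecture \cite{belolipetsky}.

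Our first step resembles the method of \cite{fanoni}. There, the length of each loop is written as an explicit function of the base point, the regions where the loops are short cover the surface, and the sum of the angles gives an equation that the loops must satisfy. In dimension $n$ these regions are tubes with ellipsoidal sections. Their volumes are given by the weights in the Selberg trace formula. Borrowed ideas are credited where they are used.

The article is organized as follows. Section \ref{preliminaries} contains the computation for the loops. In Section \ref{onedim} we show that, if $r(M)\log n$ is small, then $M$ looks at most one-dimensional around some point. In Section \ref{necks} we show that it cannot look like a long interval. The two theorems are proved in Section \ref{final}, and the Appendix treats manifolds with cusps.

\section{Notation and preliminary results}\label{preliminaries}

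A {\it hyperbolic manifold} is a finite volume quotient $M=\Gamma\backslash\HH^n$, with $n\geq2$ and $\Gamma$ discrete and torsion-free. If $M'$ is a double cover of $M$, then $r(M)\geq r(M')/2$, while the diameter and volume of $M'$ are at least those of $M$. So we may and will assume that $M$ is orientable.

The letters $c$ and $C$ denote positive universal constants, which may change from line to line. They never depend on $n$. We write $\omega_n$ for the volume of the Euclidean unit ball, so $\omega_n\leq (C/n)^{n/2}$. The results of \cite{martin,FH} will be used in the form
\begin{equation}\label{exponential}
r(M)\geq c^n.
\end{equation}

We use the hyperboloid model, with the form $\ip{x}{y}=x_0y_0-x_1y_1-\dots-x_ny_n$. Thus $\cosh d(x,y)=\ip xy$ on $\HH^n$. {\it Null vectors} are always taken future pointing, so the product of two of them is non-negative.

For $x\in\HH^n$ and $a>0$, let
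$$\Gamma(x,a)=\{\gamma\in\Gamma : d(x,\gamma x)\leq a\}.$$
Its non-trivial elements correspond to the geodesic loops of length at most $a$ based at the image of $x$. We have $\Gamma(x,a)\subseteq\Gamma(x',a+2d(x,x'))$. Covering a ball of radius $b$ by balls of radius $a/2$ gives
\begin{equation}\label{packing}
|\Gamma(x,b)|\leq (Cb/a)^n\,|\Gamma(x,a)|\qquad(0<a\leq b),
\end{equation}
as long as $b$ is bounded by a universal constant.

Suppose that $M$ is closed. An element $\gamma\neq1$ has a translation length $\ell_\gamma$ and a rotational part $A_\gamma\in \mathrm{SO}(n-1)$. Its centralizer is cyclic, with a generator of translation length $\ell^0_\gamma$. We set
$$w_\gamma=\frac{\ell_\gamma^0}{\det\left(2\cosh\ell_\gamma-A_\gamma-A_\gamma^{-1}\right)^{1/2}}>0.$$
Sums over $[\gamma]$ run over the non-trivial conjugacy classes of $\Gamma$.

\begin{lemma}\label{loops}
Let $M$ be closed and let $J(\varepsilon)=\int_M(|\Gamma(x,\varepsilon)|-1)\,dx$. Then $\vol(M)\leq J(2r(M))$ and
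$$J(\varepsilon)=\omega_{n-1}\sum_{[\gamma]}w_\gamma\,(2\cosh\varepsilon-2\cosh\ell_\gamma)_+^{(n-1)/2}.$$
In particular $J(\varepsilon)\leq\varepsilon^{n-1}J(1)$ for $\varepsilon\leq1$.
\end{lemma}

\begin{proof}
Every point is the base of a loop of length at most $2r(M)$, which gives the first claim.

Let $y(s)$ be the axis of $\gamma$ and write $x=\sqrt{1+|v|^2}\,y(s)+v$, with $v\in\RR^{n-1}$ orthogonal to the plane of the axis. In these coordinates the volume element is $ds\,dv$, and
$$2\cosh d(x,\gamma x)=2\cosh\ell_\gamma+v\cdot(2\cosh\ell_\gamma-A_\gamma-A_\gamma^{-1})v.$$
So $\{x:d(x,\gamma x)\leq\varepsilon\}$ is empty or is the product of a line and an ellipsoid. By unfolding, the class of $\gamma$ contributes to $J(\varepsilon)$ the volume of the part of this set where $0\leq s<\ell^0_\gamma$. This is the stated term. For the last claim, note that if $\ell<\varepsilon\leq1$ then
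$$\frac{\cosh\varepsilon-\cosh\ell}{\cosh1-\cosh\ell}\leq\frac{\cosh\varepsilon-1}{\cosh1-1}\leq\varepsilon^2.$$
\end{proof}

Write the eigenvalues of the Laplacian of a closed $M$ as $\lambda_j=\frac{(n-1)^2}4+t_j^2$, and let
$$N(R)=|\{j:\lambda_j\leq R^2\}|.$$
We need the Selberg trace formula (see \cite[Chapter XI]{chavel} and \cite{FBP}).

\begin{prop}\label{selberg}
Let $h$ be even, holomorphic and rapidly decreasing in a strip $|\mathrm{Im}\,t|<\frac{n-1}{2}+\varepsilon$, and write $h(t)=\int_\RR g(u)e^{itu}du$. Then
$$\sum_jh(t_j)=\vol(M)\,\frac{n\omega_n}{(2\pi)^n}\int_0^\infty h(t)p_n(t)\,dt+\sum_{[\gamma]}w_\gamma\, g(\ell_\gamma),$$
and the sums converge absolutely. Here $p_n(t)=\prod_{k=0}^{(n-3)/2}(t^2+k^2)$ for $n$ odd, and $p_n(t)=t\tanh(\pi t)\prod_{k=0}^{(n-4)/2}(t^2+(k+\frac12)^2)$ for $n$ even.
\end{prop}

About $p_n$ we only use that $0\leq p_n(t)\leq(t+n)^{n-1}$ for $t\geq0$.

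\section{Manifolds without large balls are at most one-dimensional}\label{onedim}

In this section $M$ is closed. We show that if $r(M)\log n$ is small, then $N(R)$ grows at most linearly over a long range, as it does for an interval. We then turn this into a bound on the number of separated points in a ball.

\subsection{Counting eigenvalues}

\begin{prop}\label{linear}
There are universal constants $C_0,C_1\geq1$ with the following property. For every $K_0\geq1$ there is $\varepsilon(K_0)>0$ such that, if $r(M)\log n\leq\varepsilon(K_0)$, then
$$N(Kn)\leq C_0\,K\,N(C_1n)\qquad\mbox{for }1\leq K\leq K_0.$$
\end{prop}

\begin{proof}
Write $e^{1-\cosh t}=\int G(v)e^{itv}dv$. Then $\int G=1$, and moving the contour to $\mathrm{Im}\,t=\pm1$ in the inversion formula gives $|G(v)|\leq Ce^{-|v|}$. For $L\geq1$ consider the pair
$$h_L(t)=\exp\left(1-\cosh\frac{t}{Ln}\right),\qquad g_L(u)=Ln\,G(Lnu).$$
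We have $0<h_L(t_j)\leq2$ for every $j$, and $h_L(t_j)\geq\frac12$ if $\lambda_j\leq(Ln)^2$. Let $Z(L)=\sum_jh_L(t_j)$, let $I(L)$ be the volume term in the trace formula for $h_L$, and let
$$F=\sum_{[\gamma]}w_\gamma e^{-n\ell_\gamma}.$$

We first bound $F$ from above. The function $h(t)=\frac{2n}{n^2+t^2}h_L(t)$ corresponds to the convolution $g$ of $g_L$ with $e^{-n|u|}$, and
$$\left|e^{n|u|}g(u)-1\right|\leq\int|G(v)|\left(e^{|v|/L}-1\right)dv.$$
Fix a universal $L=L_0$ for which the right-hand side is at most $\frac12$. The volume term for $h$ is positive, and $h(t_j)\leq\frac3nh_{L_0}(t_j)$. So the trace formula gives
\begin{equation}\label{Fupper}
nF\leq 6Z(L_0).
\end{equation}
On the other hand $|g_L(u)|\leq CLne^{-n|u|}$ for every $L\geq1$, so
\begin{equation}\label{Zupper}
Z(L)\leq I(L)+CLnF.
\end{equation}

Next we compare $I(L)$ with $F$. We may assume $r(M)\leq\frac12$. By Lemma \ref{loops},
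$$\vol(M)\leq\omega_{n-1}(Cr(M))^{n-1}F.$$
Put $x_0=\log(4n)$. For $x\geq0$ we have $1+x\leq(1+x_0)e^{(x-x_0)_+}$ and $n(x-x_0)_+\leq e^x/4$. Hence
$$\int_0^\infty h_L(t)p_n(t)\,dt\leq(Ln)^n\int_0^\infty e^{1-\cosh x}(1+x)^{n-1}dx\leq C(Ln)^n(1+x_0)^{n-1}.$$
Since $n^{n+1}\omega_n\omega_{n-1}\leq C^{n-1}$, we obtain
\begin{equation}\label{identity}
I(L)\leq\left(CL^2\,r(M)\log n\right)^{n-1}F.
\end{equation}

We may assume $K_0\geq2L_0$. Choose $\varepsilon(K_0)$ so that $I(L)\leq F$ for $L\leq K_0$. By (\ref{Fupper}) and (\ref{Zupper}) there is a universal $C_2$ such that
$$Z(L)\leq C_2L\,Z(L_0)\qquad\mbox{for }1\leq L\leq K_0.$$
The ratio $h_{L_0}(t)/h_{2L_0}(t)$ depends only on $t/n$ and tends to zero at infinity. So there is a universal $C_1$ such that it is at most $1/(4C_2L_0)$ at every $t_j$ with $\lambda_j>(C_1n)^2$. Then
$$Z(L_0)\leq2N(C_1n)+\frac{Z(2L_0)}{4C_2L_0}\leq2N(C_1n)+\frac12Z(L_0).$$
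Therefore $N(Kn)\leq2Z(K)\leq8C_2K\,N(C_1n)$ for $1\leq K\leq K_0$.
\end{proof}

\begin{rmk}
The factor $\log n$ in our theorems comes only from (\ref{identity}).
\end{rmk}

\subsection{From eigenvalues to sets}
The next lemma is a higher order Cheeger inequality. We use the spectral embedding as Lee, Oveis Gharan and Trevisan do in \cite{LOT}. A fourth moment, in the spirit of \cite{barak}, lets us avoid a loss depending on the number of eigenvalues. The last step follows Ledoux's proof of Buser's inequality \cite{ledoux}. We denote by $A^\rho$ the open $\rho$-neighborhood of a set $A$.

\begin{lemma}\label{sets}
Suppose $N(2C_1n)\leq2C_0C_1N(C_1n)$. Then there are compact sets $A_1,\dots,A_p\subseteq M$ of positive volume and of diameter at most $2$, with $p\geq cN(C_1n)$, such that the sets $A_i^\rho$ are pairwise disjoint and $\vol(A_i^\rho)\leq4\vol(A_i)$. Here $\rho=c_1/n$, for a universal $c_1\in(0,1]$.
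\end{lemma}

\begin{proof}
Let $R=C_1n$ and $N=N(R)$. Let $\Phi=(\varphi_1,\dots,\varphi_N)$ consist of real orthonormal eigenfunctions with eigenvalue at most $R^2$. One of them is constant, so $\Phi$ never vanishes. Set $\Psi=\Phi/|\Phi|$ and $d\mu=|\Phi|^2dx$. Then $\mu(M)=N$, $\int|\nabla\Phi|^2dx\leq R^2N$, and
\begin{equation}\label{isotropy}
\int_M(\Psi\cdot v)^2d\mu=1\qquad\mbox{for every unit vector }v\in\RR^N.
\end{equation}

{\it Step 1: a fourth moment.} The functions $f_{kl}=\varphi_k\varphi_l/|\Phi|$ satisfy $\sum\|f_{kl}\|_2^2=N$ and
$$\sum|\nabla f_{kl}|^2=\big|\nabla|\Phi|\big|^2+2|\Phi|^2|\nabla\Psi|^2\leq2|\nabla\Phi|^2.$$
So, if $\Pi$ is the spectral projection on $[0,4R^2]$, then $\sum\|\Pi f_{kl}\|_2^2\geq N/2$. Let $T$ be the operator with kernel
$$\sum f_{kl}(x)f_{kl}(y)=|\Phi(x)||\Phi(y)|(\Psi(x)\cdot\Psi(y))^2.$$
Then $\Pi T\Pi$ has trace at least $N/2$ and rank at most $N(2R)$. Taking Hilbert--Schmidt norms,
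\begin{equation}\label{fourth}
\iint(\Psi(x)\cdot\Psi(y))^4d\mu(x)d\mu(y)\geq\frac{N^2}{4N(2R)}\geq4b^2N
\end{equation}
for a universal $b>0$.

{\it Step 2: disjoint functions.} We choose points $x_1,x_2,\dots$ one at a time, and write $\tau_i(y)=|\Psi(x_i)\cdot\Psi(y)|$ and $Y_i=\bigcup_{j<i}\{\tau_j>b/4\}$. Suppose $i-1\leq b^4N/8$. By (\ref{isotropy}), $\mu(Y_i)\leq16(i-1)/b^2\leq2b^2N$, and the points $y\in Y_i$ contribute at most $\mu(Y_i)$ to (\ref{fourth}). So we can choose $x_i$ with $\int_{M\setminus Y_i}\tau_i^4d\mu\geq2b^2$. The set $\{\tau_i<b\}$ contributes at most $b^2$ to this integral, so
$$\mu(\{\tau_i\geq b\}\setminus Y_i)\geq b^2.$$
We get at least $b^4N/8$ points in this way. The Lipschitz functions
$$u_i=|\Phi|^2\left(\min\left\{\tau_i-\tfrac b2,\ \tfrac b2-\tau_1,\dots,\ \tfrac b2-\tau_{i-1}\right\}\right)_+$$
are positive on pairwise disjoint sets. They satisfy $\int u_i\geq b^3/4$ and
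$$\sum_i\int|\nabla u_i|\leq\int\left(|\Phi|^2|\nabla\Psi|+2|\Phi||\nabla\Phi|\right)\leq3\int|\Phi||\nabla\Phi|\leq3RN.$$
So at least half of them satisfy $\int|\nabla u_i|\leq Cn\int u_i$. We discard the others.

{\it Step 3: disjoint sets.} For $z\in M$ let $\chi_z(x)$ be the sum over $\gamma\in\Gamma$ of $(1-d(\tilde x,\gamma\tilde z))_+$, where tildes denote lifts, divided by the integral of $(1-d(\tilde x,\cdot))_+$ over $\HH^n$. The balls of radius $1$ and $1-\frac1n$ in $\HH^n$ have comparable volumes. So for every $x$
$$\int_M\chi_z(x)\,dz=1\qquad\mbox{and}\qquad\int_M|\nabla\chi_z(x)|\,dz\leq Cn.$$
By averaging over $z$, some non-zero function $u_i\chi_z$ satisfies $\int|\nabla(u_i\chi_z)|\leq Cn\int u_i\chi_z$. By the coarea formula it has a superlevel set $E_i$ of positive volume whose perimeter satisfies $\Per(E_i)\leq Cn\vol(E_i)$. The sets $E_i$ are pairwise disjoint and have diameter at most $2$.

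{\it Step 4: disjoint neighborhoods.} Let $P_t$ be the heat semigroup. As the Ricci curvature is $-(n-1)$, for $0<t\leq\frac1{2n}$ we have (see \cite[Section 5]{ledoux})
$$\|\nabla P_tf\|_\infty\leq t^{-1/2}\|f\|_\infty\qquad\mbox{and}\qquad\|1_E-P_t1_E\|_1\leq2\sqrt t\,\Per(E).$$
Take $\sqrt t=4c_1/n=4\rho$, with $c_1$ so small that $\|1_{E_i}-P_t1_{E_i}\|_1\leq\vol(E_i)/10$. Then $E_i\cap\{P_t1_{E_i}\geq\frac34\}$ contains a compact set $A_i$ of volume at least $\vol(E_i)/2$. By the gradient bound, $A_i^\rho\subseteq\{P_t1_{E_i}>\frac12\}$. This last set has volume at most $2\vol(E_i)$, and these sets are pairwise disjoint because $\sum_iP_t1_{E_i}\leq1$.
\end{proof}

\subsection{Separated points}
Any configuration of separated points has a small copy next to any given set. This is a case of the Monge--Mather shortening principle \cite[Chapter 8]{villani}. We need constants independent of $n$, so we give a proof.

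\begin{lemma}\label{transport}
Let $A\subseteq M$ be compact of positive volume. Let $q_1,\dots,q_m$ be points at mutual distance at least $\eta$, each within distance $D$ of every point of $A$, and let $0<\lambda\leq1/(n\cosh D)$. Then there are sets $S_1,\dots,S_m\subseteq A^{\lambda\cosh D}$, at mutual distance at least $\lambda\eta/2$, with $\vol(S_j)\geq\vol(A)/(3m)$.
\end{lemma}

\begin{proof}
Take an optimal coupling, for the cost $\cosh d_M$, between the normalized volume on $A$ and the uniform measure on $\{q_1,\dots,q_m\}$. Let $B_j$ be the set of $a\in A$ such that $(a,q_j)$ is in its support. Then $\vol(B_j)\geq\vol(A)/m$. The support of an optimal coupling is cyclically monotone \cite[Theorem 5.10]{villani}. So for $a\in B_j$ and $a'\in B_k$
\begin{equation}\label{monotone}
\cosh d_M(a,q_j)+\cosh d_M(a',q_k)\leq\cosh d_M(a,q_k)+\cosh d_M(a',q_j).
\end{equation}
Remove from $B_j$ the cut locus of $q_j$, which has measure zero. Given a point of $B_j$, lift the minimizing segment from it to $q_j$ to a segment $[a,q]$ in $\HH^n$, of length $d$. Move $a$ along the segment to
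$$z=\frac{a+\lambda q}{\beta},\qquad\mbox{where }\ \beta=\sqrt{1+2\lambda\cosh d+\lambda^2}\leq1+\lambda\cosh d\leq1+\frac1n.$$
Let $S_j\subseteq M$ be the set of points obtained. We have $\sinh d(a,z)=\lambda\sinh d/\beta$, so $S_j\subseteq A^{\lambda\cosh D}$. The new distance $d'=d(z,q)$ satisfies
$$\frac{\sinh d'}{\sinh d}=\frac1\beta\qquad\mbox{and}\qquad\frac{\partial d'}{\partial d}=\frac{1+\lambda\cosh d}{\beta^2}\geq\frac1\beta.$$
So the map $B_j\to S_j$ is injective with Jacobian at least $\beta^{-n}\geq\frac13$.

Now take points of $S_j$ and $S_k$, with $j\neq k$, at distance $\delta$. Lift them to points $z,z'$ at distance $\delta$, and lift their segments to $[a,q]\ni z$ and $[a',q']\ni z'$. Distances in $\HH^n$ are at least those in $M$, so $d(q,q')\geq\eta$, and (\ref{monotone}) gives $\ip{a-a'}{q-q'}\leq0$. Write $Q(v)=-\ip vv$. Since $Q(a-a')\geq0$,
$$4\lambda^2\sinh^2\frac\eta2\leq\lambda^2Q(q-q')\leq Q(\beta z-\beta'z')\leq2\beta\beta'(\cosh\delta-1)\leq16\sinh^2\frac\delta2.$$
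It follows that $\delta\geq\lambda\eta/2$.
\end{proof}

\begin{prop}\label{covering}
Suppose $K_0\geq2C_1$ and $r(M)\log n\leq\varepsilon(K_0)$. Then there is a point $x\in M$ with the following property. For all $D\geq1$ and $C_D/K_0\leq\eta\leq1$, the ball of radius $D$ about $x$ contains at most $C_D\,\eta^{-3/2}$ points at mutual distance at least $\eta$. Here $C_D$ depends only on $D$.
\end{prop}

\begin{proof}
By Proposition \ref{linear}, Lemma \ref{sets} applies. Let $k_i(K)$ be the largest number of non-zero Lipschitz functions with disjoint supports in $A_i^\rho$ and Rayleigh quotient at most $(Kn)^2$. By the min-max principle,
$$\sum_{i=1}^pk_i(K)\leq N(Kn)\leq CKp\qquad\mbox{for }1\leq K\leq K_0.$$
Multiply by $K^{-3/2}$ and sum over the powers of two $K\in[1,K_0]$. We find an index $i$ such that $k_i(K)\leq CK^{3/2}$ for all these $K$. Let $A=A_i$ and choose $x\in A$.

Suppose we have $m$ points as in the statement. Apply Lemma \ref{transport} with $D+2$ in place of $D$ and with $\lambda=\rho/(2\cosh(D+2))$. Put $\delta=\lambda\eta/2$. The closed $\delta/3$-neighborhoods of the sets $S_j$ are disjoint and lie in $A^\rho$, so at least half of them have volume at most $8\vol(A)/m$. For these $j$, the function $(1-3d(\cdot,S_j)/\delta)_+$ has Rayleigh quotient at most $216/\delta^2=(C'_Dn/\eta)^2$, where $C'_D\geq 1$ depends only on $D$. Let $K$ be the first power of two above $C'_D/\eta$. If $\eta\geq2C'_D/K_0$, then $K\leq K_0$ and $m/2\leq k_i(K)\leq CK^{3/2}$.
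\end{proof}

\section{Manifolds without large balls have no necks}\label{necks}

An {\it $L$-neck} in $M$ is a minimizing unit speed geodesic $y:[-4L,4L]\to M$ such that every point at distance at most $3L$ from $y(0)$ is within $e^{-L}$ of the image of $y$. For instance, a cusp contains $L$-necks for every $L$. This section is devoted to the following result.

\begin{prop}\label{noneck}
There is a universal constant $L$ such that every hyperbolic manifold of dimension $n\geq L$ with an $L$-neck satisfies $r(M)>\frac14$.
\end{prop}

The cross-section of a neck lifts to an almost homogeneous hypersurface of $\HH^n$. Our argument is a coarse substitute for Cartan's classification of the homogeneous ones \cite{cartan}.

\subsection{Moving a point at infinity}
A point where two maximal cusps or tubes touch has large injectivity radius, because there is no room for a third one (compare \cite{gendulphe,przeworski}). The next lemma is a local form of this observation.

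\begin{lemma}\label{moving}
There is a universal $R_0$ such that, if $r(M)\leq\frac14$, then for every $z\in\HH^n$ and every null vector $\xi$ with $\ip z\xi=1$ there is $\gamma\in\Gamma(z,R_0)$ with $\ip\xi{\gamma\xi}\geq1$.
\end{lemma}

\begin{proof}
Write $\xi=z-\nu$, with $\nu$ a unit tangent vector at $z$. Let $\theta(\ell)=1+200e^{-\ell/2}$, so $\theta(\ell)<\frac\pi2$ for $\ell\geq12$. Call $\gamma\in\Gamma$ {\it outward} if $\ell=d(z,\gamma z)\geq12$ and the following two angles are at most $\theta(\ell)$: the angle $\varphi$ at $z$ between $\nu$ and the direction of $\gamma z$, and the angle $\varphi'$ at $\gamma z$ between $\gamma\nu$ and the direction of $z$. For an outward element,
$$\ip\xi{\gamma\xi}\geq(1+\cos\varphi\cos\varphi')\cosh\ell+(\cos\varphi+\cos\varphi')\sinh\ell-1\geq1.$$
The pairs of fixed points of loxodromic elements of a lattice are dense in $\partial\HH^n\times\partial\HH^n$ \cite{eberlein}. A high power of an element with both fixed points near the direction $\nu$ is outward. So there is an outward $\gamma$ with $\ell$ minimal, and it is enough to bound this $\ell$. Below, $o(1)$ denotes a quantity tending to zero as $\ell\to\infty$, uniformly in everything else.

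Let $z_1=z$, $z_2=\gamma z$ and $t=\ell/2$, and let $p$ be the midpoint of $[z_1,z_2]$. Some non-trivial element moves $p$ by at most $\frac12$. It has infinite order, so one of its powers $g$ satisfies $\frac14\leq d(p,gp)\leq\frac12$. We claim that
\begin{equation}\label{gap}
d(z_i,gz_j)\notin\left[12,\ell-\tfrac1{10}\right]\qquad\mbox{for }i,j\in\{1,2\}.
\end{equation}
Suppose $\ell'=d(z_i,gz_j)$ lies in this interval, and let $\psi$ be the angle at $z_i$ between $p$ and $gz_j$. By the law of cosines,
$$2\sinh t\,\sinh\ell'\,\sin^2(\psi/2)\leq\cosh d(p,gz_j)\leq\cosh(t+\tfrac12),$$
so $\psi\leq5e^{-\ell'/2}\leq\theta(\ell')-\theta(\ell)$. The same bound holds for the angle at $gz_j$ between $gp$ and $z_i$. Hence $\gamma^{1-i}g\gamma^{j-1}$ is outward, which contradicts the minimality of $\ell$. This proves (\ref{gap}).

Seen from $p$, each point $gz_j$ makes an angle at most $\frac\pi2$ with some $z_i$. For this $i$ we have $\cosh d(z_i,gz_j)\leq\cosh t\cosh(t+\frac12)$, so
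$$d(z_i,gz_j)\leq\ell+\tfrac12-\log2+o(1).$$
If $\ell$ is large, (\ref{gap}) forces $d(z_i,gz_j)<12$. So $gz_1$ and $gz_2$ are both within $12$ of the geodesic through $z_1$ and $z_2$. Since $gp=(gz_1+gz_2)/(2\cosh t)$, the point $gp$ is within $o(1)$ of this geodesic. As $\frac14\leq d(p,gp)\leq\frac12$, there is an $i$ with $d(z_i,gp)\leq t-\frac14+o(1)$. Then $d(z_i,gz_j)\leq\ell-\frac14+o(1)$ for both $j$. If $\ell$ is large, (\ref{gap}) shows that both distances are less than $12$, so $\ell=d(gz_1,gz_2)<24$, a contradiction.
\end{proof}

\subsection{Counting loops along a neck}
For the rest of the section, suppose that $r(M)\leq\frac14$ and that $M$ has an $L$-neck, where $L$ is large and $n\geq L$. Put $\sigma=e^{-L}$. All constants, including those implied by $O(\cdot)$, are independent of $L$ and $n$. We write $X\preceq Y$ if $X\leq C^nY$, and $X\approx Y$ if $X\preceq Y\preceq X$.

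Lift the neck to a geodesic $y(s)=e^s\xi_++e^{-s}\xi_-$, where $\xi_\pm$ are null vectors with $\ip{\xi_+}{\xi_-}=\frac12$. The definition gives:
\begin{enumerate}
\item[(N1)] $d(y(s),\gamma y(t))\geq|s-t|$ for all $\gamma\in\Gamma$ and $s,t\in[-4L,4L]$;
\item[(N2)] every $x\in\HH^n$ with $d(x,y(0))\leq3L$ is within $\sigma$ of a point $gy(s)$, with $g\in\Gamma$ and $|s|\leq 4L$.
\end{enumerate}
By (N1), the parameter $s$ in (N2) satisfies $|s-t|\leq d(x,y(t))+\sigma$ for all $t\in[-4L,4L]$.

We call a point {\it bounded} if it is at distance $O(1)$ from $y(0)$, and an element $g$ {\it bounded} if $gy(0)$ is. We use the Euclidean norm $|v|^2=2\ip v{y(0)}^2-\ip vv$ on $\RR^{n+1}$. Then $|\ip vw|\leq|v||w|$, and bounded elements have operator norm $O(1)$. For all $x,x'\in\HH^n$ we have $d(x,x')\leq|x-x'|$, and for bounded points $|x-x'|=O(d(x,x'))$.

For $\gamma\in\Gamma$ consider the non-negative numbers
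$$P_\pm=\ip{\xi_\pm}{\gamma\xi_\pm},\qquad U=\ip{\xi_+}{\gamma\xi_-},\qquad V=\ip{\xi_-}{\gamma\xi_+}.$$
They determine the lengths of the loops along the neck, because
\begin{equation}\label{expand}
\cosh d(y(s),\gamma y(t))=P_+e^{s+t}+P_-e^{-s-t}+Ue^{s-t}+Ve^{t-s}.
\end{equation}

\begin{lemma}\label{growth}
Let $\delta(s)=\cosh d(y(s),\gamma y(s))-1$. For $|s|\leq4L-1$ and every $t$,
$$P_+e^{2s}+P_-e^{-2s}\leq2\delta(s)\qquad\mbox{and}\qquad\delta(t)\leq3e^{2|t-s|}\delta(s).$$
\end{lemma}

\begin{proof}
We have $\delta(s)=E(s)+W$, where $E(s)=P_+e^{2s}+P_-e^{-2s}$ and $W=U+V-1$. Apply (N1) to the pairs $(s+1,s-1)$ and $(s-1,s+1)$ and add the results. By (\ref{expand}) we get $E(s)+W\cosh2\geq0$, so $E(s)\leq2\delta(s)$. The second inequality follows, since $E(t)\leq e^{2|t-s|}E(s)$ and $W\leq\delta(s)$.
\end{proof}

\begin{lemma}\label{vectors}
\begin{enumerate}
\item If $g$ and $g'$ are bounded, then $\ip{g\xi_+}{g'\xi_-}\geq\frac12-O(\sigma^2)$.
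\item If $\gamma$ is bounded, $\sigma\leq\tau\leq1$ and $\ip{\xi_\pm}{\gamma\xi_\pm}=O(\tau^2)$, then $|\gamma\xi_\pm-\xi_\pm|=O(\tau)$.
\item For $0\leq u\leq L/2$, the elements of $\Gamma(y(\pm u),e^{-u})$ are bounded and move $\xi_\pm$ by $O(e^{-2u})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\gamma=g^{-1}g'$. The numbers $P_\pm,U,V$ are $O(1)$, since their sum is. Now use (N1) and (\ref{expand}) with $s=L$ and $t=-L$.

(2) By symmetry we consider $\xi_+$. Write $\gamma\xi_+=2V\xi_++2P_+\xi_-+w$, with $w$ orthogonal to $\xi_\pm$. This vector is null, so $|w|^2=4VP_+$, and $\gamma\xi_+=2V\xi_++O(\tau)$. Pairing with $\gamma\xi_-$ gives $\frac12=2UV+O(\tau)$. By (1), both $U$ and $V$ are at least $\frac12-O(\sigma^2)$. Hence $2V=1+O(\tau)$.

(3) Here $\delta(\pm u)\leq e^{-2u}$. Lemma \ref{growth} gives $\delta(0)\leq3$ and $P_\pm\leq2e^{-4u}$, and we apply (2).
\end{proof}

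Near a neck, the orbits of $\Gamma$ are as dense as (\ref{packing}) allows.

\begin{lemma}\label{regular}
If $d(x,y(0))\leq2L$ and $\sigma\leq a\leq1$, then $|\Gamma(x,a)|\approx a^n|\Gamma(x,1)|$.
\end{lemma}

\begin{proof}
By (\ref{packing}) we only need to show $|\Gamma(x,a)|\preceq a^n|\Gamma(x,1)|$. By (N2) and (\ref{packing}) we may assume that $x=y(s)$, with $|s|\leq2L+1$.

The unit ball about $y(s)$ contains at least $(c/a)^n$ points at mutual distance at least $40a$. Each is within $a$ of a point $gy(t)$ with $|t-s|\leq2$. So there is a single $t$, with $|t-s|\leq2$, such that a proportion at least $a/3\geq e^{-n}/3$ of them are within $2a$ of points $g_jy(t)$. The elements $g_j$ lie in $\Gamma(y(s),5)$, and the points $g_jy(t)$ are at mutual distance at least $36a$.

By Lemma \ref{growth}, the elements of $\Gamma(y(s),a)$ move $y(t)$ by at most $2\sqrt3e^2\sinh(a/2)\leq14a$. So the sets $g_j\Gamma(y(s),a)$ are pairwise disjoint. They lie in $\Gamma(y(s),6)$, and we conclude by (\ref{packing}).
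\end{proof}

In a cusp the number of short loops grows as we go deeper. Lemma \ref{moving} prevents this here.

\begin{lemma}\label{constant}
Let $m(s)=|\Gamma(y(s),1)|$. Then $m(s)\approx m(0)$ for $|s|\leq L/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{moving}, applied to $y(0)$ and $2\xi_+$, there is a bounded $g$ with $\ip{\xi_+}{g\xi_+}\geq\frac14$. The point $x\in\HH^n$ proportional to $\xi_++g\xi_+$ is then bounded.

Let $0\leq u\leq L/2$ and $\Lambda=\Gamma(y(u),e^{-u})$. Consider the map $(\alpha,\beta)\mapsto\alpha g\beta$ on $\Lambda\times\Lambda$. Its values are bounded, so their number is $\preceq m(0)$. If $\alpha g\beta=\alpha'g\beta'$, then by Lemma \ref{vectors} the element
$$\alpha^{-1}\alpha'=g\beta\beta'^{-1}g^{-1}$$
moves both $\xi_+$ and $g\xi_+$ by $O(e^{-2u})$. So it lies in $\Gamma(x,Ce^{-2u})$. By Lemma \ref{regular}, the fibers of the map have size $\preceq e^{-2un}m(0)$. Hence
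$$e^{-2un}m(u)^2\preceq|\Lambda|^2\preceq e^{-2un}m(0)^2,$$
that is, $m(u)\preceq m(0)$.

The same argument works in the direction of $\xi_-$. It also works, together with Lemma \ref{vectors}, with any $y(s)$, $|s|\leq L/2$, as the origin. This gives the remaining inequalities.
\end{proof}

Writing $m=m(0)$, we have shown that
\begin{equation}\label{count}
|\Gamma(y(s),a)|\approx a^nm\qquad\mbox{for }|s|\leq L/2\mbox{ and }\sigma\leq a\leq1.
\end{equation}

\subsection{Too many loops}
Let $\Lambda_\pm=\Gamma(y(\pm L/2),\sqrt\sigma)$. Then $|\Lambda_\pm|\approx\sigma^{n/2}m$, and the elements of $\Lambda_\pm$ are bounded and move $\xi_\pm$ by $O(\sigma)$. We will show that the product $\Lambda_+\Lambda_-\Lambda_+$ is too large to consist of bounded elements.

First we discard the elements of $\Lambda_-$ that hardly move $\xi_+$. Let $\sigma\leq\kappa\leq1$, and suppose that $\gamma\in\Lambda_-$ satisfies $\ip{\xi_+}{\gamma\xi_+}<\kappa^2$. By Lemma \ref{vectors}, it moves $\xi_+$ by $O(\kappa)$. So it moves the point $y(s)$ with $e^{2s}=\sigma/\kappa$ by $O(\sqrt{\kappa\sigma})$. By (\ref{count}) the number of such elements is at most $(C\sqrt\kappa)^n|\Lambda_-|$, with $C$ independent of $\kappa$. We can therefore fix a universal $\kappa$ such that, for $L$ large, the set
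$$\Lambda_-'=\{\gamma\in\Lambda_-:\ip{\xi_+}{\gamma\xi_+}\geq\kappa^2\}$$
contains at least half of $\Lambda_-$.

The next lemma says that four lifts of the neck cannot form a non-degenerate ideal quadrilateral. We write $v\simeq w$ if $|v-w|=O(\sigma)$.

\begin{lemma}\label{quadrilateral}
Let $\gamma,\gamma'\in\Lambda'_-$ and let $f\in\Gamma$ be bounded, with $f\xi_+\simeq\xi_+$ and $f\gamma'\xi_+\simeq\gamma\xi_+$. Then $|f\xi_--\xi_-|=O(\sqrt\sigma)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be either $\xi_-$ or $f\xi_-$. Using the hypotheses and $\gamma\xi_-\simeq\xi_-\simeq\gamma'\xi_-$, we find in both cases
$$\ip{\xi_+}\zeta\simeq\tfrac12\qquad\mbox{and}\qquad\ip{\gamma\xi_+}\zeta\simeq\tfrac12.$$
Let $k=(2\ip{\xi_+}{\gamma\xi_+})^{-1/2}\leq1/\kappa$. Then $x=k(\xi_++\gamma\xi_+)$ is a bounded point of $\HH^n$, and $\ip x\zeta\simeq k$. By (N2),
$$x\simeq e^sg\xi_++e^{-s}g\xi_-$$
with $g$ bounded and $s=O(1)$. Pair this relation with $g\xi_-$ and then with $\zeta$. By Lemma \ref{vectors}(1) we get
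$$\tfrac12e^s\geq k-O(\sigma)\qquad\mbox{and}\qquad k\geq\tfrac12e^s+e^{-s}\ip{g\xi_-}\zeta-O(\sigma).$$
So $\ip{g\xi_-}\zeta=O(\sigma)$. By Lemma \ref{vectors}(2), applied to $g$ and to $f^{-1}g$, both $\xi_-$ and $f\xi_-$ are within $O(\sqrt\sigma)$ of $g\xi_-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noneck}]
Consider the map $(\alpha,\gamma,\beta)\mapsto\alpha\gamma\beta$ on $\Lambda_+\times\Lambda'_-\times\Lambda_+$. Its domain has size $\approx\sigma^{3n/2}m^3$. Its values are bounded, so their number is $\preceq m$. We fix a triple $(\alpha,\gamma,\beta)$ and count the triples $(\alpha',\gamma',\beta')$ with the same product.

The element $f=\alpha^{-1}\alpha'$ satisfies $f\xi_+\simeq\xi_+$. From $f\gamma'\beta'=\gamma\beta$ we also get $f\gamma'\xi_+\simeq\gamma\xi_+$. By Lemma \ref{quadrilateral}, $f$ moves the point
$$y(L/4)=\sigma^{-1/4}\xi_++\sigma^{1/4}\xi_-$$
by $O(\sigma^{3/4})$. So by (\ref{count}) the number of choices for $\alpha'$ is $\preceq\sigma^{3n/4}m$.

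Given $\alpha'$, any two solutions $(\gamma',\beta')$ and $(\gamma'',\beta'')$ satisfy $\gamma'^{-1}\gamma''=\beta'\beta''^{-1}$. This element moves both $\xi_-$ and $\xi_+$ by $O(\sigma)$, so it lies in $\Gamma(y(0),C\sigma)$. Hence the number of solutions is $\preceq\sigma^nm$. Altogether,
$$\sigma^{3n/2}m^3\preceq m\cdot\sigma^{3n/4}m\cdot\sigma^nm.$$
This says that $e^{L/4}\leq C$, which is false once $L$ exceeds a universal constant.
\end{proof}

\section{The lower bounds for the maximum injectivity radius}\label{final}

We now combine Propositions \ref{covering} and \ref{noneck}. We use two standard facts on a complete geodesic space with curvature bounded below in the sense of Alexandrov (see \cite{BGP} and \cite[Chapter 15]{AKP}). If its Hausdorff dimension is finite, then it is an integer. If it is at most one, then the space is a point, a circle or a closed interval of $\RR$, possibly unbounded.

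\begin{proof}[Proof of Theorem \ref{diameter}]
Suppose the theorem is false. Then there are hyperbolic manifolds $M_i$ of dimension $n_i$, whose diameters tend to infinity, with $r(M_i)\log n_i\to0$. By (\ref{exponential}), $n_i\to\infty$. By Proposition A in the Appendix, we may assume that all $M_i$ are closed.

Apply Proposition \ref{covering} with values of $K_0$ tending to infinity. We get points $x_i\in M_i$ with the following property. For each $D\geq1$ and $\eta\in(0,1]$, and for all large $i$, the ball of radius $D$ about $x_i$ is covered by $C_D\eta^{-3/2}$ balls of radius $\eta$. By Gromov's compactness theorem, a subsequence of $(M_i,x_i)$ converges in the pointed Gromov--Hausdorff topology to a proper geodesic space $X$. This space is unbounded and has Hausdorff dimension at most $\frac32$.

The four point comparison for curvature at least $-1$ holds in each $M_i$ by Toponogov's theorem. It does not involve the dimension and it passes to the limit. So $X$ has curvature at least $-1$, and is therefore a line or a half-line.

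Let $L$ be as in Proposition \ref{noneck}. Choose $o\in X$ such that the ball of radius $6L$ about $o$ is an interval of length $12L$. Take points of $M_i$ converging to the two points at distance $5L$ from $o$, and join them by a minimizing geodesic. These geodesics converge to the segment of length $10L$ centered at $o$. So for large $i$ their central parts of length $8L$ are $L$-necks. Proposition \ref{noneck} gives $r(M_i)>\frac14$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{diameter} we may assume that $M$ has diameter less than $D$, and hence is closed. We may also assume $r=r(M)\leq\frac12$. The translates of the Dirichlet domain at $x$ by the elements of $\Gamma(x,1)$ lie in a ball of radius $D+1$. So $|\Gamma(x,1)|\vol(M)\leq C^n\omega_n$ for every $x$, and $J(1)\leq C^n\omega_n$. By Lemma \ref{loops}, inequality (\ref{exponential}) and $\omega_n\leq\vol(\Sph^n)$,
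$$\vol(M)\leq J(2r)\leq(2r)^{n-1}J(1)\leq(Cr)^n\vol(\Sph^n).$$
This proves the first claim.

If $n$ is even, the Gauss--Bonnet formula gives $\vol(M)=\frac12\vol(\Sph^n)|\chi(M)|\geq\frac12\vol(\Sph^n)$. The second claim follows after decreasing $c$.
\end{proof}

\section*{Appendix}

Lemma \ref{moving} also gives a short proof that manifolds with cusps contain a ball of universal radius. This fact is due to Gendulphe \cite{gendulphe}, whose constant is better than the one below.

\begin{propapp}
Every non-compact hyperbolic manifold of finite volume satisfies $r(M)>\frac14$.
\end{propapp}

\begin{proof}
Lift an embedded cusp to a horoball $H$, so that every $\gamma\in\Gamma$ either preserves $H$ or maps it to a disjoint horoball. Choose $z\in H$ at distance more than $R_0$ from $\partial H$. Let $\xi$ be the null vector representing the center of $H$, normalized by $\ip z\xi=1$. Every $\gamma\in\Gamma(z,R_0)$ preserves $H$, so $\ip\xi{\gamma\xi}=0$. By Lemma \ref{moving}, this is impossible if $r(M)\leq\frac14$.
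\end{proof}

\end{document}
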